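\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title[Nodal topology and action of nonradial solutions]{Nodal topology and action of nonradial solutions of nonlinear scalar field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy solutions of $-\Delta u=g(u)$ in $\R^N$, $N\geq2$, where $g$ is a $\cC^1$ nonlinearity of Berestycki--Lions type whose derivative is H\"older continuous at the origin. We prove that every compact hypersurface of $\R^N$, however knotted, linked or nested, becomes after a dilation and an arbitrarily small isotopy a union of components of the nodal set of such a solution. Neither oddness of $g$ nor any nondegeneracy is assumed. If $g$ is odd and has a nondegenerate positive solution, we also show that every large number $E$ lies within $E^{-\mu}$ of the action of a solution, for some $\mu>0$. Both results apply to the cubic equation in $\R^3$.
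\end{abstract}
\maketitle

\section*{Introduction}
\setcounter{section}{1}

This paper concerns the nonzero solutions, or \emph{bound states}, of
\begin{equation}\label{eq}
-\Delta u=g(u)\quad\text{in }\R^N,\qquad u\in H^1(\R^N)\cap L^\infty(\R^N),\qquad N\geq2.
\end{equation}
With $G(s)=\int_0^sg(t)\,dt$ and $2^*=\frac{2N}{N-2}$, our assumptions are:
\begin{itemize}
\item[(g0)] $g\in\cC^1(\R)$ and $g(0)=0$;
\item[(g1)] $g'(0)<0$, and $g'(s)=g'(0)+O(|s|^\gamma)$ as $s\to0$ for some $\gamma\in(0,1]$;
\item[(g2)] $\limsup_{|s|\to\infty}g(s)s/|s|^{2^*}\leq0$ if $N\geq3$, and $\limsup_{|s|\to\infty}g(s)se^{-as^2}\leq0$ for every $a>0$ if $N=2$;
\item[(g3)] $G(\xi_-)>0$ and $G(\xi_+)>0$ for some $\xi_-<0<\xi_+$.
\end{itemize}
Compared with the conditions of Berestycki and Lions \cite{BL1,BL2}, we ask for more regularity and we drop oddness. The powers $g(s)=-s+|s|^{p-2}s$ with $p>2$ subcritical are the main examples. Bound states are the profiles of standing waves of nonlinear Schr\"odinger and Klein--Gordon equations. Their action is
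$$J(u)=\frac12\int_{\R^N}|\nabla u|^2\,dx-\int_{\R^N}G(u)\,dx.$$

A positive bound state is radial and decreasing about some point \cite{GNN,LiNi}. Berestycki and Lions found infinitely many radial solutions and asked whether nonradial ones exist \cite[Section 10.8]{BL2}. The first examples are due to Bartsch and Willem \cite{BW} and to Lorca and Ubilla \cite{LU}. For continuous odd $g$ and $N\geq4$ the question was answered by Mederski \cite{M}, who obtained infinitely many solutions if $N\ne5$; see also \cite{JL}, and \cite{JiLuo} for $N=5$. Assuming that $g$ is odd and has a nondegenerate positive solution, Musso, Pacard and Wei \cite{MPW} constructed nonradial solutions for all $N\geq2$. Ao, Musso, Pacard and Wei \cite{AMPW} found solutions of the planar cubic equation with no symmetry.

These works leave open how far from radial a bound state can be. The nodal set of a radial solution consists of concentric spheres, and one may ask which other compact hypersurfaces can occur. Our main result is that all of them do.

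\begin{Th}\label{Th1}
Assume (g0)--(g3). Let $\Sigma\subset\R^N$ be a smooth compact hypersurface without boundary, not necessarily connected, and let $\eps>0$. Then there are a bound state $u$, a number $R>0$ and a $\cC^2$-diffeomorphism $\Phi$ of $\R^N$, isotopic to the identity and with $\sup_x|\Phi(x)-x|<\eps$, such that $R\,\Phi(\Sigma)$ is a union of connected components of $u^{-1}(0)$ and $\nabla u\neq0$ on $R\,\Phi(\Sigma)$. There are such solutions with arbitrarily large action.
\end{Th}

For instance, $-\Delta u+u=u^3$ has finite energy solutions in $\R^3$ with compact nodal surfaces of any genus, and with nodal tori around any given knot or link. The solutions we construct have further nodal components, which we do not prescribe. Condition (g3) is necessary for a nodal set to be present at all.

\begin{Prop}\label{PropSharp}
Assume (g0) and (g1). If (g3) fails, then every bound state has constant sign, and hence is radial.
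\end{Prop}

Our second result concerns the values of the action. For a power nonlinearity and $N\geq3$ there is, up to sign, one radial bound state with a given number of nodes \cite{Tang}. So the radial solutions occupy only $O(E)$ levels below $E$. The nonradial ones asymptotically fill the gaps. A positive bound state $Q$ is \emph{nondegenerate} if the kernel of $-\Delta-g'(Q)$ in $H^1(\R^N)$ is spanned by $\partial_1Q,\dots,\partial_NQ$. This holds for powers; see \cite{Kwong,MPW}.

\begin{Th}\label{Th2}
Assume (g0) and (g1), that $g$ is odd, and that there is a nondegenerate positive bound state. Then there is $\mu>0$ such that for every sufficiently large $E$ some nonradial bound state $u$ satisfies $|J(u)-E|\leq E^{-\mu}$.
\end{Th}

Level sets of arbitrary topology were obtained by Enciso and Peralta-Salas for linear elliptic equations \cite{EP1} and for bounded solutions of the Allen--Cahn equation \cite{EP2}. Their starting point is Runge approximation for a linear equation. That route is not available here. The linearization of \eqref{eq} at $0$ has no nonzero bounded solutions, and by the maximum principle $u$ is of order one somewhere in each nodal domain.

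We glue many distant positive and negative bumps instead. Bumps of equal sign attract and bumps of opposite sign repel, so their centres must form a framework in equilibrium. This mechanism comes from \cite{MPW,AMPW}, which in turn follow Kapouleas \cite{Kap}. Our supporting frame is an $N$-dimensional version of the two concentric polygons of \cite{MPW}. Three further ingredients are needed.

The first is an exact expression of the force on a bump as a sum of pair forces, each known up to a small \emph{relative} error at every distance. It lets us hang successive generations of chains on the frame, each exponentially weaker than the one that carries it. The last generation holds a nearly periodic array of bumps whose signs are free. The second is a description of the nodal set through the signs of the nearest bumps, in the spirit of Viro's patchworking \cite{Viro}. Here the chains that hold the array have to cross $\Sigma$ without changing its topology. The third is a curve of approximate solutions, obtained from minimality on the Pohozaev manifold, which replaces nondegeneracy. The use of the compact set of least energy solutions for this purpose goes back to Byeon and Jeanjean \cite{BJ}.

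Section \ref{sec:curve} contains the curve of approximate solutions and Section \ref{sec:red} the reduction to pair forces. In Section \ref{sec:bal} we solve the equilibrium equations. The results stated above are proved in Section \ref{sec:proofs}.

\section{A curve through the least energy solutions}\label{sec:curve}

After rescaling $x$ we have $g'(0)=-1$. Put
$$f(s)=g(s)+s,\qquad H(s)=G(s)+s^2/2,\qquad \nu=\gamma/4,$$
and fix $\delta>0$ such that $g'\leq-1/2$ on $[-\delta,\delta]$. Let $K$ be the decaying fundamental solution of $-\Delta+1$, and let $\psi=-K'$, a positive decreasing function of $r=|x|$. As $r\to\infty$, both $K$ and $\psi$ are asymptotic to the same positive multiple of
$$W(r)=(1+r)^{-(N-1)/2}e^{-r}.$$
Moreover $(\log\psi)'=-1+O(1/r)$, while $(\log\psi)''$ and $(K/\psi)'$ are $O(r^{-2})$.

Let $\cY$ be the space of continuous functions with $\|\rho\|=\sup e^{(1+\nu)|x|}|\rho(x)|<\infty$. Since $W(x-y)\leq W(x)/W(y)$, and $K$ and $\nabla K$ are locally integrable,
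\begin{equation}\label{eq:conv}
|K*\rho|+|\nabla K*\rho|\leq C\|\rho\|W .
\end{equation}
For radial $\rho$ put $a(\rho)=\int e^{y_1}\rho(y)\,dy$. Then, for $|x|\geq1$,
\begin{equation}\label{eq:far}
|K*\rho-a(\rho)K|+|\nabla K*\rho-a(\rho)\nabla K|\leq C\|\rho\|e^{-\nu|x|/4}W .
\end{equation}
To see this, use the mean value property of $\Delta v=v$ on $|y|\leq|x|/2$, and \eqref{eq:conv} with $\nu/2$ on the rest. Both estimates hold with any other positive number in place of $\nu$.

Given a radial $\zeta\in\cC_c^\infty(\R^N)$, define a map of $\cY\times\R\times\R^N$ into itself by
$$\cT(\rho,b,z)=\big(\rho-f(K*\rho)-(b+z\cdot x)\zeta,\ (K*\rho)(0),\ \nabla(K*\rho)(0)\big).$$
It is $O(N)$-equivariant. By (g1) and \eqref{eq:conv} it is of class $\cC^1$, and $D\cT$ is uniformly continuous on bounded sets.

\begin{Prop}\label{PropCurve}
Assume (g0)--(g3). There are $\zeta$, compact intervals $I_-\subset(-\infty,0)$ and $I_+\subset(0,\infty)$, and a $\cC^1$ map $\alpha\mapsto(\rho_\alpha,\beta(\alpha))\in\cY\times\R$ on $I=I_-\cup I_+$, with $\rho_\alpha$ radial, such that the following hold for $Q_\alpha=K*\rho_\alpha$.
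\begin{itemize}
\item[(i)] $\cT(\rho_\alpha,\beta(\alpha),0)=(0,\alpha,0)$, and $D\cT$ is invertible at $(\rho_\alpha,\beta(\alpha),0)$.
\item[(ii)] $Q_\alpha$ and $a(\alpha):=a(\rho_\alpha)$ have the sign of $\alpha$, $|Q_\alpha|\geq W/C$, and $\int\zeta\,x\cdot\nabla Q_\alpha\neq0$.
\item[(iii)] $\beta$ takes nonzero values of opposite signs at the two ends of $I_+$, and likewise of $I_-$.
\end{itemize}
\end{Prop}

\begin{proof}
We construct $I_+$. The same argument for $-g(-s)$ gives $I_-$, and we take the radius $r_0$ below large enough for both.

\emph{Step 1: compactness.} We may assume $g(\xi_+)>0$. Let $\xi_1\in(\xi_+,\infty]$ be the first zero of $g$ after $\xi_+$. Let $\tilde g$ be the odd function equal to $g$ on $[0,\xi_1)$ and to $0$ on $[\xi_1,\infty)$, with primitive $\tilde G$. Set
$$P(u)=\frac{N-2}2\int|\nabla u|^2-N\int\tilde G(u),\qquad\cM=\{u\in H^1(\R^N)\setminus\{0\}:P(u)=0\}.$$
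We use the following facts from \cite{BL1,BGK,JT}. Every nonzero solution for $\tilde g$ lies on $\cM$, where the action equals $\frac1N\int|\nabla u|^2$. The action has a minimum $c>0$ on $\cM$, attained at a positive radial nonincreasing solution.

Let $\cQ$ be the set of all such minimizing solutions. For $Q\in\cQ$, uniqueness for the radial initial value problem gives $\tilde g(Q(0))>0$. Hence $\delta<Q(0)<\xi_1$, $Q''(0)<0$, and $Q$ solves \eqref{eq}.

The function $\frac12Q'^2+G(Q)$ decreases to $0$, so $-Q'\geq\sqrt{-2G(Q)}\geq Q/\sqrt2$ where $Q\leq\delta$. If $Q(r)=\delta$, this yields $Nc\geq r^{N-1}\delta^2/C$. Thus there is $r_0$, independent of $Q$, with $Q\leq\delta$ for $r\geq r_0$. Since $\sqrt{-2G(s)}/s\to1$ as $s\downarrow0$, we also get $|f(Q)|\leq Ce^{-(1+3\nu)r}$ for $r\geq r_0$, uniformly in $Q$.

Suppose $\alpha=Q(0)>4\delta$ and put $r_1^2=N\alpha/\max_{[0,\alpha]}\tilde g$. The equation gives $Q(r_1)\geq\alpha/2$, so by the Cauchy--Schwarz inequality
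$$\alpha^2/16\leq\big(Q(r_1)-Q(r_0)\big)^2\leq C\int_{r_1}^{r_0}r^{1-N}\,dr.$$
By (g2) the right side is $o(\alpha^2)$ as $\alpha\to\infty$. So $\cQ$ is uniformly bounded, and $\{f(Q):Q\in\cQ\}$ is compact in $\cY$. The heights $Q(0)$ form a compact set, and $f(Q)$ depends continuously on $Q(0)$. Let $I_0$ be a connected component of the set of heights. It is a point or a compact interval.

Comparison with $K((1+\nu/8)x)$ near infinity shows that $Q$ is not $O(e^{-(1+\nu/4)|x|})$. Hence $a(f(Q))>0$ and $Q\geq W/C$, by \eqref{eq:far}.

\emph{Step 2: invertibility.} Choose $\zeta\geq0$, $\zeta\neq0$, supported in $\{|x|>r_0\}$. At $(f(Q),0,0)$ the operator $D\cT$ is a compact perturbation of the identity. Let $(\rho,b,z)$ be in its kernel, and put $v=K*\rho$ and $L_Q=-\Delta-g'(Q)$. Then
$$L_Qv=(b+z\cdot x)\zeta,\qquad v(0)=0,\qquad\nabla v(0)=0.$$
Testing with $z\cdot\nabla Q$ gives $z=0$. The spherical mean $\bar v$ vanishes for $r\leq r_0$, by uniqueness for the initial value problem. For $r\geq r_0$ the operator $L_Q$ satisfies the maximum principle, so $b\neq0$ would force $\bar v'(r_0)\neq0$ by Hopf's lemma. Thus $b=0$ and $\bar v=0$.

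On spherical harmonics of degree one, $-Q'\geq0$ is the first eigenfunction of $L_Q$, with eigenvalue $0$. On higher degrees $L_Q$ is therefore positive. Hence $v=t\cdot\nabla Q$ for some $t\in\R^N$, and $t=0$ because $Q''(0)\neq0$.

By the inverse function theorem, the curve $Q(0)\mapsto(f(Q),0,0)$ extends from $I_0$ to a $\cC^1$ curve of solutions of $\cT=(0,\alpha,0)$ on a neighbourhood of $I_0$. By equivariance $\rho_\alpha$ is radial and $z=0$, so that
\begin{equation}\label{eq:Qalpha}
-\Delta Q_\alpha=g(Q_\alpha)+\beta(\alpha)\zeta .
\end{equation}
Near $I_0$ we have (i), (ii) and $0<Q_\alpha<\xi_1$.

\emph{Step 3: $\beta$ takes both signs in every neighbourhood of $I_0$.} This is clear unless $\beta'=0$ on $I_0$, which we now assume. For $\alpha\in I_0$, the function $\partial_\alpha Q_\alpha$ is then a radial element of $\ker L_{Q_\alpha}$ with value $1$ at the origin. By the maximum principle it has no zero in $r\geq r_0$. So $\chi(\alpha):=\int\zeta\,\partial_\alpha Q_\alpha$ does not vanish on $I_0$.

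The Pohozaev identity for \eqref{eq:Qalpha} gives $P(Q_\alpha)=O(\beta)$. On $I_0$ we have $P'(Q_\alpha)\zeta=-2\int g(Q_\alpha)\zeta>0$. So for $\alpha$ near $I_0$ there is $t=O(\beta)$ with $Q_\alpha+t\zeta\in\cM$. As $J'(Q_\alpha)=\beta\zeta$, there is a constant $C$ such that
$$c\leq J(Q_\alpha+t\zeta)\leq J(Q_\alpha)+C\beta(\alpha)^2=:j(\alpha).$$
Now $j=c$ on $I_0$, and $j'=\beta\,(\chi+2C\beta')$, where the bracket has a fixed sign near $I_0$.

If $\beta$ did not take both signs near $I_0$, then $j$ would be monotone there. It would therefore equal $c$ on an interval strictly larger than $I_0$. On that interval $\beta=0$, so $Q_\alpha$ is a positive solution with action $c$, and it is decreasing by \cite{LiNi}. This contradicts the choice of $I_0$. We take for $I_+$ the interval between two points near $I_0$ at which $\beta$ has opposite signs.
\end{proof}

\section{Reduction to pair forces}\label{sec:red}

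From now on $\mu$ denotes a positive constant which may decrease from line to line. The constants in this section do not depend on the number of bumps.

\begin{Prop}\label{PropRed}
Let $(x_i)_{i\in V}$ be finitely many points of $\R^N$ whose minimal distance $d$ is sufficiently large, and let $\alpha_i\in I$. There are functions $v_i$, numbers $b_i$ and vectors $F_{ij}=-F_{ji}$, continuous in $(x,\alpha)$ and equivariant under isometries and relabelling, such that
\begin{gather}
|b_i-\beta(\alpha_i)|\leq Ce^{-\mu d},\label{eq:b}\\
|v_i(x_i+\cdot)-Q_{\alpha_i}|+|\nabla v_i(x_i+\cdot)-\nabla Q_{\alpha_i}|\leq Ce^{-\mu d}W,\label{eq:v}\\
F_{ij}=\psi(|x_j-x_i|)\Big(a(\alpha_i)a(\alpha_j)\frac{x_j-x_i}{|x_j-x_i|}+O(e^{-\mu d})\Big)\quad\text{for all }i\neq j.\label{eq:F}
\end{gather}
If $b_i=0$ and $\sum_{j\neq i}F_{ij}=0$ for every $i$, then $u=\sum_iv_i$ is a bound state.
\end{Prop}

\begin{proof}
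Put $r_i(y)=|y-x_i|$, $r=\min_ir_i$ and $\chi_i=e^{-3r_i}/\sum_je^{-3r_j}$. For $\rho_i$ in a fixed bounded subset of $\cY$ define
$$v_i=(K*\rho_i)(\cdot-x_i),\qquad u=\sum_iv_i,\qquad\cR_i=\chi_if(u)-f(v_i).$$
We shall solve
\begin{equation}\label{eq:sys}
\cT(\rho_i,b_i,z_i)=\big(\cR_i(x_i+\cdot),\alpha_i,0\big),\qquad i\in V.
\end{equation}
The first component of \eqref{eq:sys} reads
\begin{equation}\label{eq:vi}
(-\Delta+1)v_i=\chi_if(u)+\big(b_i+z_i\cdot(y-x_i)\big)\zeta(y-x_i).
\end{equation}

\emph{Solving \eqref{eq:sys}.} The points are separated, so $|u|\leq C(1+r)^Ne^{-r}$. Hence
\begin{equation}\label{eq:bounds}
|f'(u)|\leq Ce^{-3\nu r},\quad|f(u)|\leq Ce^{-(1+3\nu)r},\quad|H(u)|\leq Ce^{-(2+3\nu)r},\quad\chi_i\leq e^{-3(r_i-r)} .
\end{equation}
In particular $|\cR_i|\leq Ce^{-(1+3\nu)r_i}$. Where $r_i\leq d/2$ we also have $r=r_i$ and
$$|u-v_i|\leq Cd^Ne^{-(d-r_i)},\qquad 1-\chi_i\leq Cd^Ne^{-3(d-2r_i)}.$$
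Together these give
\begin{equation}\label{eq:R}
|\cR_i|\leq C\exp\big(-(1+2\nu)\max\{r_i,d/2\}\big),\qquad\|\cR_i(x_i+\cdot)\|\leq Ce^{-\nu d/2}.
\end{equation}
The derivative of $\cR_i$ in a direction $(\dot\rho_j)$ with $\max_j\|\dot\rho_j\|\leq1$ is
$$\chi_if'(u)(\dot u-\dot v_i)+\big(\chi_if'(u)-f'(v_i)\big)\dot v_i .$$
The first term obeys \eqref{eq:R}. In the second, the bracket is $O(e^{-3\nu r_i})$ and tends to $0$ as $d\to\infty$, uniformly for bounded $r_i$. So the map $(\rho_i)\mapsto(\cR_i(x_i+\cdot))$ has Lipschitz constant $o(1)$ for the norm $\max_i\|\rho_i\|$.

By Proposition \ref{PropCurve}(i) and the compactness of $I$, $\cT$ has a uniformly Lipschitz local inverse on a ball of fixed radius about each $(0,\alpha,0)$. The contraction principle gives a locally unique solution of \eqref{eq:sys}, with
\begin{equation}\label{eq:close}
\|\rho_i-\rho_{\alpha_i}\|+|b_i-\beta(\alpha_i)|+|z_i|\leq Ce^{-\nu d/2}.
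\end{equation}
It is continuous in the data, and equivariant by uniqueness. This proves \eqref{eq:b} and \eqref{eq:v}.

\emph{The forces.} Define
$$F_{ij}=\int\rho_i(y-x_i)\nabla v_j\,dy+\int H(u)\,(\chi_j\nabla\chi_i-\chi_i\nabla\chi_j)\,dy .$$
This is antisymmetric in $(i,j)$, since $\nabla K$ is odd. The first integral equals $(\nabla K*\rho)(x_i-x_j)$ with $\rho=\rho_i(-\,\cdot)*\rho_j$. In the space with exponent $\nu/2$, this $\rho$ differs from the radial function $\rho_{\alpha_i}*\rho_{\alpha_j}$ by $O(e^{-\nu d/2})$. Also $a(\rho_{\alpha_i}*\rho_{\alpha_j})=a(\alpha_i)a(\alpha_j)$. By \eqref{eq:conv} and \eqref{eq:far}, the first integral has the form \eqref{eq:F}. By \eqref{eq:bounds}, the second integrand is bounded by
$$6\chi_i\chi_j|H(u)|\leq Ce^{-(1+3\nu/2)(r_i+r_j)}.$$
So the second integral is $O(e^{-(1+\nu)|x_i-x_j|})$, and \eqref{eq:F} follows.

Finally, use $F_{ii}=0$, $\sum_j\chi_j=1$ and $\int H(u)\nabla\chi_i=-\int\chi_if(u)\nabla u$. With \eqref{eq:vi} we obtain
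$$\sum_jF_{ij}=\int\big(\rho_i(y-x_i)-\chi_if(u)\big)\nabla u\,dy=\int(b_i+z_i\cdot y)\,\zeta(y)\nabla u(x_i+y)\,dy .$$
If $b_i=0$, the right side is $\big(\frac1N\int\zeta\,y\cdot\nabla Q_{\alpha_i}\big)z_i+o(|z_i|)$ as $d\to\infty$, and it vanishes only for $z_i=0$. When all $b_i$ and $z_i$ vanish, the sum of the equations \eqref{eq:vi} is \eqref{eq}.
\end{proof}

\section{Balanced configurations}\label{sec:bal}

Let $\lambda=\psi^{-1}$ and $\Lambda(F)=\lambda(|F|)F/|F|$. The map $\Lambda$ is a homeomorphism of $\R^N\setminus\{0\}$. For large $r$ and $|\log t|\leq r/4$,
\begin{equation}\label{eq:lambda}
\lambda(t\psi(r))=r-\log t+O(|\log t|/r).
\end{equation}
Put $B=1+2\max_{\alpha\in I}\big|\log|a(\alpha)|\big|$ and fix $k\geq13$ so large that
$$s_k=2\sin(\pi/k)\qquad\text{satisfies}\qquad h:=\log(1/s_k)>8B .$$
Let $\mathbf r=\cos(\pi/k)e_1+\sin(\pi/k)e_2$. Let $\cG$ be the finite group generated by the reflections in the hyperplanes $e_2^\perp,\dots,e_N^\perp$ and in $\operatorname{span}(\mathbf r,e_3,\dots,e_N)$.

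A \emph{configuration} is a finite set of points $y_i$ with signs $\sigma_i=\pm1$. A \emph{member} is a sequence of equally spaced points on a segment whose signs are either constant (a \emph{cable}) or alternating (a \emph{strut}). Two consecutive points form a \emph{link}.

Given positive integers $p,q,n$, we define the \emph{frame}. Take two positive junctions
$$y_{\rm in}=\frac p{s_k}\mathbf r+n(e_3+\dots+e_N),\qquad y_{\rm out}=2y_{\rm in},$$
the following members, and all their images under $\cG$.
\begin{itemize}
\item \emph{Sides}: a cable of $p$ links from $y_{\rm in}$, and a strut of $2p$ links from $y_{\rm out}$, to their mirror images in $e_2^\perp$.
\item \emph{Posts}: for each $j\geq3$, a cable of $2n$ links from $y_{\rm in}$, and a strut of $4n$ links from $y_{\rm out}$, to their mirror images in $e_j^\perp$.
\item The \emph{spoke}: a cable of $q$ links from $y_{\rm in}$ to $y_{\rm out}$.
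\end{itemize}
The links of the sides and posts have length $1$. Those of the spoke have length $1+\vartheta:=|y_{\rm in}|/q$.

The number $s_k$ is an algebraic integer in $(0,1)$, hence irrational. So there are infinitely many pairs $(p,q)$ with $0<p-s_kq<1/q$. We fix $n$ and let $p\to\infty$ along these pairs. Then
\begin{equation}\label{eq:L}
0<\vartheta\leq C/p^2,\qquad L:=h/\vartheta\geq p^2/C .
\end{equation}

We consider configurations obtained from the frame by adding, one after another, a fixed number of $\cG$-orbits of members, called \emph{chords}. Each chord joins two points already present and has $O(p)$ links, of length in $[1,C]$. The frame and the individual chords are the \emph{blocks}. The \emph{own points} of the frame are all its points, and those of a chord are its interior points. The \emph{spacing} of a chord is its link length, and that of the frame is $1$. We require:
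\begin{itemize}
\item[(S)] There is $\theta>0$, independent of $p$, such that if $y_i$ is an own point of a block of spacing $t$, and $y_j$, $j\ne i$, is not linked to $y_i$ in that block, then $|y_i-y_j|\geq t+\theta$.
\end{itemize}
The frame alone satisfies (S) for large $p$. Indeed, its members meet at angles with cosine less than $1/4$, and disjoint members are at distance at least $2$.

\begin{Prop}\label{PropBal}
Assume (S). For large $p$ there are $\ell\in[L/2,2L]$, points $x_i$ with $|x_i/\ell-y_i|\leq C/p$, and $\alpha_i\in I$ of sign $\sigma_i$, for which the function $u=\sum v_i$ of Proposition \ref{PropRed} is a bound state.
\end{Prop}

\begin{proof}
Let $\mathcal D$ be the compact convex set of triples $(\ell,\alpha,\xi)$ with the following properties: $\ell\in[L/2,2L]$; the family $\alpha_i\in I_{\sigma_i}$ is $\cG$-invariant; and $\xi_{ij}=-\xi_{ji}\in\R^N$ is a $\cG$-equivariant family, indexed by oriented links, with $|\xi_{ij}|\leq B$. The vector $\xi_{ij}$ will measure the deviation of a link from the model law $x_j-x_i=\Lambda(\sigma_i\sigma_jF_{ij})$.

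\emph{Step 1: positions.} Take a unit vector $\omega=\omega_0\mathbf r+\sum_{j\geq3}\omega_je_j$ with positive coefficients, and put
$$T=\omega_0\psi(\ell)/s_k,\qquad T_j=\omega_j\psi(\ell).$$
Once the ends of a member are placed, we place its other points by requiring that $x_j-x_i-\xi_{ij}$ be the same vector along all its links. Call this the \emph{step} of the member.

Along a side or a post, the sum of the $\xi_{ij}$ is normal to the mirror, by equivariance. So there are unique positions of the two junctions in $\operatorname{span}(\mathbf r,e_3,\dots,e_N)$ for which the sides and posts listed above have the steps $-\lambda(T)e_2$ and $-\lambda(T_j)e_j$. We extend the placement by $\cG$.

We want the step of the spoke to be $\ell\omega$. For $j\geq3$, the $j$-th component of this condition is
$$q\ell\omega_j-n\lambda(\omega_j\psi(\ell))=\Xi_j,$$
where $\Xi_j=O(q)$ is linear in $\xi$. The left side increases with $\omega_j$. By \eqref{eq:lambda} and \eqref{eq:L} there is a unique solution, continuous in $(\ell,\xi)$, and $\omega_j=n/q+O(1/\ell)$. This determines $\omega$. Comparison with the unit vector $y_{\rm in}/|y_{\rm in}|$ gives
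$$\omega_0=\frac p{s_kq(1+\vartheta)}+O\Big(\frac1{q\ell}\Big).$$
The step of the spoke is now $\ell\omega+\frac p{s_kq}\Psi\,\mathbf r$, where
$$\Psi=\lambda(T)-\frac{s_kq}p\ell\omega_0+\Xi_0,\qquad|\Xi_0|\leq\frac{p+2p+s_kq}pB\leq4B .$$
Since $\lambda(T)=\ell-h+o(1)$, we have $|\Psi-(\vartheta\ell-h)|\leq4B+o(1)$. By the choice of $k$,
\begin{equation}\label{eq:Psi}
\Psi<0\ \text{ if }\ell=L/2,\qquad\Psi>0\ \text{ if }\ell=2L .
\end{equation}

We then place the chords in their given order. The junctions are within $O(p)$ of $\ell y_{\rm in}$ and $\ell y_{\rm out}$, and each member adds an error $O(p)$. Hence $|x_i-\ell y_i|\leq Cp\leq C\ell/p$ for all $i$. In particular, Proposition \ref{PropRed} applies.

\emph{Step 2: effective forces.} Consider a block of spacing $t$. For an own point $i$, let $f_i$ be the sum of $F_{ij}$ over all $j\ne i$ not linked to $i$ in the block. Let $\phi_{ij}=-\phi_{ji}$ be the family on the links of the block, of least Euclidean norm, such that $\sum_j\phi_{ij}=f_i$ at every own point. For a chord such families clearly exist. For the frame they exist because it is connected and $\sum_if_i$, being fixed by $\cG$, is zero.

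The family $\phi$ is continuous in the data and equivariant. Comparing it with a solution supported on a spanning tree, and using (S), we get
$$|\phi_{ij}|\leq Cp^2\max|f_i|\leq Cp^3e^{-(t+\theta/2)\ell}.$$
The links of the block have length $(t+o(1))\ell$. So by \eqref{eq:F} and \eqref{eq:L}, the forces $\tilde F_{ij}:=F_{ij}+\phi_{ij}$ satisfy
\begin{equation}\label{eq:Ftilde}
\sigma_i\sigma_j\tilde F_{ij}=\psi(|x_j-x_i|)\Big(|a(\alpha_i)a(\alpha_j)|\frac{x_j-x_i}{|x_j-x_i|}+O(e^{-\mu\ell})\Big).
\end{equation}
By construction, the total force $\sum_{j\neq i}F_{ij}$ on a point equals the sum of $\tilde F_{ij}$ over its links in its own block.

\emph{Step 3: a fixed point.} Let $\varsigma_\pm$ be the sign of $\beta$ at the right end of $I_\pm$. Put
$$\xi'_{ij}=x_j-x_i-\Lambda(\sigma_i\sigma_j\tilde F_{ij}).$$
Let $\ell'$ be the point of $[L/2,2L]$ nearest to $\ell-\Psi$, and $\alpha_i'$ the point of $I_{\sigma_i}$ nearest to $\alpha_i-\varsigma_{\sigma_i}b_i$. By \eqref{eq:lambda} and \eqref{eq:Ftilde}, $|\xi'_{ij}|\leq B-1+o(1)$. Thus $(\ell,\alpha,\xi)\mapsto(\ell',\alpha',\xi')$ is a continuous self-map of $\mathcal D$, and Brouwer's theorem gives a fixed point.

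At the fixed point, \eqref{eq:Psi}, \eqref{eq:b} and Proposition \ref{PropCurve}(iii) exclude the ends of the intervals. Hence $\Psi=0$ and all $b_i=0$. Moreover, on each member $\sigma_i\sigma_j\tilde F_{ij}$ is $\Lambda^{-1}$ of the step. As $\sigma_i\sigma_j$ is constant along a member, the total force vanishes at its interior points. At the inner junction, the spoke, the two sides and the posts contribute
$$\psi(\ell)\omega-s_kT\,\mathbf r-\sum_{j\geq3}T_je_j=0 .$$
At the outer junction each of these three terms changes sign. So all total forces vanish, and $u$ is a bound state.
\end{proof}

\section{Proofs of Theorems \ref{Th1} and \ref{Th2} and of Proposition \ref{PropSharp}}\label{sec:proofs}

We call the direction $e_N$ \emph{vertical}.

\subsection{A polyhedral model of $\Sigma$}
Cubical models of submanifolds are familiar; see for instance \cite{BHV}. We need one whose corners are of a special kind.

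Replace $\Sigma$ by a large dilate. Write $\Sigma=\{\varphi=0\}$, where $0$ is a regular value of the smooth function $\varphi$, and $\varphi<0$ outside a compact set. A \emph{cell} is a product $c_1\times\dots\times c_N$ in which each factor is an integer or an interval $[i,i+1]$ with $i\in\Z$. Let $X$ be the union of the cells at all of whose vertices $\varphi>0$.

To $y\in\R^N$ we attach a cell $c(y)$. For $j=N,N-1,\dots,1$ in turn, put
$$\delta_j=\frac14+\frac1{8N}\sum_{i>j}\iota_i .$$
If $\dist(y_j,\Z)\leq\delta_j$, let $\iota_j=1$ and let $c_j$ be the integer nearest to $y_j$. Otherwise let $\iota_j=0$ and let $c_j$ be the interval $[i,i+1]$ containing $y_j$.

The walls $y_j\in\frac1{8N}\Z$ $(j<N)$ and $y_N\in\frac14+\frac12\Z$ cut $\R^N$ into closed \emph{boxes}, inside each of which $c(y)$ is constant. A box is \emph{positive} if that cell lies in $X$, and \emph{negative} otherwise. Let $\Omega$ be the union of the positive boxes. A horizontal layer of boxes is \emph{even} if $\iota_N=1$ inside it, and \emph{odd} otherwise.

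For $y\in\partial\Omega$, let $A$ be the set of $j$ such that $y$ lies on a wall normal to $e_j$. Label the boxes containing $y$ by $\eta\in\{\pm1\}^A$, where $\eta_j=1$ is the side on which $\dist(y_j,\Z)$ is smaller; in case of a tie choose either side. Let $A'\subset A$ be the set of variables on which the sign of the box depends.

A vector field \emph{enters} $\Omega$ if its inward normal component is positive on every closed face of $\partial\Omega$. A \emph{smoothing} of $\partial\Omega$ is the level set $1/2$ of a mollification of the indicator function of $\Omega$. The gradient of the mollified function is an average of nearby inward normals. So a sufficiently fine smoothing is a smooth hypersurface, crossed transversally and inwards by any given continuous field that enters $\Omega$.

\begin{Lem}\label{LemPoly}
(a) At each $y\in\partial\Omega$, the sign of the box is a nondecreasing function of $(\eta_j)_{j\in A'}$ for the lexicographic order in which larger indices come first. In particular, at every horizontal face of $\partial\Omega$, the set $\Omega$ lies on the side of the even layer.

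(b) Every sufficiently fine smoothing of $\partial\Omega$ is the image of $\Sigma$ under a smooth ambient isotopy which moves points by at most a constant depending only on $N$.
\end{Lem}

\begin{proof}
(a) Let $y^0,y^1$ be at distance less than $1/(8N)$. Suppose that at the largest index $j$ where their $\iota$'s differ we have $\iota_j(y^1)=1$. By downward induction, for all $i<j$ we get $\delta_i(y^1)\geq\delta_i(y^0)+1/(8N)$ and $\iota_i(y^1)\geq\iota_i(y^0)$. Hence $c(y^1)\subset c(y^0)$.

Now run through $j=N,\dots,1$. We keep a family of boxes at $y$ on which $\iota_{j+1},\dots,\iota_N$ are constant, starting with all of them. If $\iota_j$ is constant on the family too, we keep the family. Otherwise $\iota_j=1$ exactly when $\eta_j=1$. By the previous paragraph, either all boxes of the family with $\eta_j=1$ are positive, or all those with $\eta_j=-1$ are negative. We then keep the other half. At the end $c$ is constant on the family. A sign function computed in this way is lexicographically nondecreasing in the variables used.

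(b) We use a standard fact. Suppose a shell is swept out by flow segments of a smooth field, and each segment meets each of two compact hypersurfaces inside the shell once and transversally. Then sliding along the segments gives an ambient isotopy from one hypersurface to the other.

Let $Z_0=-(\sin2\pi y_j)_j$ and $X_t=\{\dist_\infty(\cdot,X)\leq t\}$. For $t<1/2$ the set $X_t$ is obtained like $\Omega$, with all $\delta_j=t$. Thus $X_{1/4}\subset\Omega\subset X_{3/8}$, and $Z_0$ enters both $\Omega$ and $X_t$. Its flow carries each $\partial X_t$, $0<t<1/2$, to another. So fine smoothings of $\partial\Omega$ and $\partial X_{1/4}$ are isotopic along $Z_0$.

In the $2\sqrt N$-neighbourhood of $\Sigma$, let $\mathbf n$ be the gradient of the signed distance, pointing towards $\{\varphi>0\}$. Let $\chi$ be smooth and odd, with $t\chi(t)\geq0$, $\chi(t)=0$ for $|t|\leq1/(4N)$, and $\chi(t)=t$ for $|t|\geq1/(2N)$. Put
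$$Z_1=(\chi(\mathbf n_j))_j+Z_0/(4N).$$
Then $Z_1\cdot\mathbf n\geq1/4$.

Consider a face of $X_{1/4}$ with outward normal $e_j$; the case $-e_j$ is symmetric. It corresponds to a cell $c\subset X$, with $c_j$ a point, such that $c+[0,1]e_j\not\subset X$. So $\varphi>0$ at some vertex of $c$, and $\varphi\leq0$ at its translate by $e_j$. Hence $\mathbf n_j\leq0$ somewhere between them. If the dilation is large, $\mathbf n$ varies slowly, so $\chi(\mathbf n_j)\leq0$ on the face. Therefore $Z_1$ enters $X_{1/4}$, and $\Sigma$ is isotopic along $Z_1$ to a fine smoothing of $\partial X_{1/4}$. All the segments used have length bounded in terms of $N$.
\end{proof}

\subsection{A separating vector field}
Fix $1\leq w_1<\dots<w_{N-1}\leq4/3$. Apply the diagonal linear map $\mathbf D$, depending only on $N$, which turns the boxes into translates of
$$\prod_{j<N}\big[-\tfrac32w_j,\tfrac32w_j\big]\times[-1,1].$$
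We keep the notation $\Omega$. The \emph{markers} of a box are the $2(N-1)$ points displaced from its centre by $\pm w_je_j$, $j<N$. They carry the sign of the box. The \emph{axes} are the vertical lines through the centres of the boxes. By reflection in the walls, the markers nearest to a point belong to boxes containing that point.

For $t<3/2$, let $\Pi_t$ be the union, over the horizontal faces of boxes that lie in $\partial\Omega$, of the concentric closed rectangles with half-sides $tw_j$.

\begin{Lem}\label{LemZ}
(a) Every point of $\partial\Omega\setminus\Pi_1$ is strictly closer to some marker than to all the axes.

(b) There is a smooth field $Z$ which enters $\Omega$, equals the inward unit normal near $\Pi_{1.3}$, and satisfies
\begin{equation}\label{eq:sep}
Z(y)\cdot(y^+-y^-)>0
\end{equation}
whenever $y\in\partial\Omega$, and $y^+$, $y^-$ are a positive and a negative marker among those nearest to $y$.
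\end{Lem}

\begin{proof}
Let $y$ lie in a box centred at the origin. Its squared distance to the axis is $|y|^2-y_N^2$. Its squared distance to the nearer of $\pm w_je_j$ is $|y|^2-\gamma_j$, where
$$\gamma_j=2w_j|y_j|-w_j^2 .$$
If $|y_j|>w_j$, then $\gamma_j>1\geq y_N^2$. This proves (a).

The requirements in (b) are convex, and a vector that fulfils them at $y$ does so at nearby points of $\partial\Omega$. By a partition of unity it suffices to find a vector at each $y\in\partial\Omega$. If $A=\{N\}$, take the inward unit normal.

Otherwise $\gamma_j=2w_j^2>0$ for $j\in A\setminus\{N\}$, and these values are distinct. The nearest markers then form sets $O_i$, one for each index $i$ maximizing $\gamma_i$, and at most one such $i$ belongs to $A$. Each $O_i$ is an orbit of the reflections in the walls through $y$, with one marker in each box at $y$.

For $j\in A'$ let $Z\cdot e_j=\pm8^j$, pointing to the side $\eta_j=1$. For $j\in A\setminus A'$ let $Z\cdot e_j=0$. Then $Z$ points inwards on all faces through $y$. On $O_i$, the scalar product with $Z$ equals
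$$\text{const}+\sum_{j\in A'}8^jd_{ij}\eta_j,$$
where $d_{ij}\in[1/2,2]$ is the distance from the points of $O_i$ to the $j$-th wall. This is strictly increasing in the lexicographic order. By Lemma \ref{LemPoly}(a), some threshold separates the positive markers of $O_i$ from its negative ones.

If $i\notin A$, the $i$-th coordinate is a nonzero constant on $O_i$ and zero on the other orbits. So the components $Z\cdot e_i$, $i\notin A$, can be chosen to make all these thresholds equal. This gives \eqref{eq:sep}.
\end{proof}

Let $\Theta_t$ be the flow of $Z$. Fix a small $\tau>0$ such that the points $\Theta_t(y)$, with $y\in\partial\Omega$ and $|t|\leq\tau$, form a collar of $\partial\Omega$ with the following properties:
\begin{itemize}
\item its segments have length less than $1$ and are vertical over $\Pi_{1.3}$;
\item \eqref{eq:sep} holds at all its points;
\item the conclusion of Lemma \ref{LemZ}(a) holds at its points over the closure of $\partial\Omega\setminus\Pi_{1.2}$.
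\end{itemize}
This is possible by compactness.

\subsection{The configuration}
Translate the picture so that the boxes are centred at the points $(3w_1i_1,\dots,3w_{N-1}i_{N-1},2i_N)$, $i\in\Z^N$, and the even layers have even $i_N$. We can also arrange that $\Omega$ lies in the union $\mathcal B$ of the boxes with $1\leq i_j\leq M$ for all $j$, at a distance of several box diameters from $\partial\mathcal B$.

Let $m\equiv1\pmod4$ be large, and put $\kappa=2/m$ and $\varrho=Nm/2$. Choose integers $m_1,\dots,m_{N-1}$ such that, as $m\to\infty$,
$$m_1\cos(\pi/k)/\varrho\to3w_1,\qquad jm_j/\varrho\to3w_j\quad(2\leq j<N).$$
Take the frame with $n$ a multiple of $2\cdot N!$ larger than $5(M+1)\varrho$.

Let $\cP_1$ consist of the points number $m_1,2m_1,\dots,Mm_1$ of the spoke, counted from $y_{\rm in}$. For $j=2,\dots,N$ in turn, join each point of $\cP_{j-1}$ to its mirror image in $e_j^\perp$ by a chord. Give it $4\lfloor p/8\rfloor$ links if $j=2$, and $2n/j$ links if $j\geq3$. Its spacing then tends to $j$ as $p\to\infty$, and its number of links is divisible by $4$. For $j<N$ these chords are positive cables, and $\cP_j$ consists of their points number $m_j,2m_j,\dots,Mm_j$, counted from the midpoint in the direction $e_j$. For $j=N$ they are struts, which we call \emph{columns}. Here and below we add all images under $\cG$.

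We describe the rest in the coordinates
$$z=(y-o_p)/\varrho,\qquad o_p=\frac p{s_k}\cos(\pi/k)\,e_1,$$
in the limit $p\to\infty$. There is one column for each axis of $\mathcal B$, and it tends to that axis as $m\to\infty$. It has a point of sign $(-1)^i$ at each height $i\kappa$. Since $m\equiv1\pmod 4$, its top and bottom points in a layer are positive if the layer is even, and negative if it is odd. In each box we select two points of the column, of opposite signs. One is at the central height. The other is its upper neighbour in an even layer, and its lower neighbour in an odd layer.

For any two horizontally adjacent boxes of $\mathcal B$, with signs $\sigma$ and $\sigma'$, we add a chord of three links between selected points of the two boxes. If $\sigma=\sigma'$ it is a cable of that sign. If $\sigma\neq\sigma'$ it is a strut with signs $-\sigma,\sigma,\sigma',-\sigma'$. In both cases the two interior points have signs $\sigma$ and $\sigma'$, and they tend to the corresponding markers as $m\to\infty$. We call them the \emph{displaced markers}. Their vertical displacement lies in $[0,\kappa]$ in even layers and in $[-\kappa,0]$ in odd layers.

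We check (S) for fixed large $m$, in the limit $p\to\infty$.
\begin{itemize}
\item A chord of spacing $2$ meets the spoke at an angle whose cosine is $\sin(\pi/k)<1/4$. Its first interior point is at distance at least $\sqrt{5-4\sin(\pi/k)}>2$ from the points of the spoke other than its end.
\item For $j\geq3$, a chord of spacing $j$ meets chords of spacing $j-1$ at right angles.
\item Chords of these $N-1$ generations are at a distance of order $m$ or more from all members of the frame, and of these generations, which they do not meet.
\item In the coordinates $z$, a chord of three links has spacing close to some $w_j\leq4/3$. The height of a displaced marker differs from that of the adjacent end by at most $\kappa/3$. So the other points of that column are strictly farther away than this end. All remaining unlinked points are at distance at least $\sqrt2-o(1)$ as $m\to\infty$.
\item The displaced markers are at distance at least $1-o(1)>\kappa$ from the columns.
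\end{itemize}
Thus (S) holds.

Let $\tau_m:\partial\Omega\to[3\kappa/4,\tau]$ be continuous, equal to $3\kappa/4$ on $\Pi_{1.2}$ and to $\tau$ outside $\Pi_{1.3}$. Put
$$\cC=\{\Theta_t(y):y\in\partial\Omega,\ |t|\leq\tau_m(y)\}.$$

\begin{Lem}\label{LemCollar}
For large $m$, the limit configuration has the following properties.

(a) If $z\in\cC$ and its nearest points include a positive one $z^+$ and a negative one $z^-$, then $Z(z)\cdot(z^+-z^-)>0$.

(b) For $y\in\partial\Omega$, all points nearest to $\Theta_{\pm\tau_m(y)}(y)$ have the sign $\pm$.
\end{Lem}

\begin{proof}
Over the closure of $\partial\Omega\setminus\Pi_{1.2}$, the nearest points are displaced markers once $m$ is large. Over the closure of $\partial\Omega\setminus\Pi_{1.3}$ both claims hold for the true markers. They persist for large $m$ by compactness.

Consider a rectangle of $\Pi_{1.3}$. Measure heights from its face, and suppose that $\Omega$ lies below it; the other case is symmetric. The points nearest to $z\in\cC$ are then displaced markers of the two adjacent boxes or, over $\Pi_{1.2}$ only, the points of the column at heights $\pm\kappa/2$. By Lemma \ref{LemPoly}(a) the lower layer is even. So the point at height $-\kappa/2$ is positive, and the one at height $\kappa/2$ is negative.

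All positive candidates therefore lie lower than all negative ones, which gives (a). The candidates also form vertical pairs of opposite signs, whose midpoints have heights in $[-\kappa/2,\kappa/2]$. Since $\tau_m\geq3\kappa/4$, this gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{Th1}}
Fix $m$ as in Lemma \ref{LemCollar}. Let $u$ and $\ell$ be given by Proposition \ref{PropBal}, and put $U_p(z)=u(\ell(o_p+\varrho z))$. We claim that for large $p$
\begin{equation}\label{eq:claim}
\pm U_p(\Theta_{\pm\tau_m(y)}(y))>0\ \ \text{for }y\in\partial\Omega,\qquad Z\cdot\nabla U_p>0\ \ \text{on }\cC\cap U_p^{-1}(0).
\end{equation}

By compactness it suffices to check this along sequences $z_p\to z\in\cC$. Evaluate all functions at $\ell(o_p+\varrho z_p)$, and put $S=\sum_i|v_i|$. By \eqref{eq:v} and Proposition \ref{PropCurve}(ii), $\sigma_iv_i$ is positive and comparable to $W(\cdot-x_i)$. Let $z^i$, $i\in V_0$, be the points of the limit configuration nearest to $z$. There are $O(p)$ bumps and $\ell\geq p^2/C$, so the bumps outside $V_0$ contribute $o(S)$ to $u$ and to $\nabla u$. Thus
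$$u=\sum_{i\in V_0}\sigma_i|v_i|+o(S).$$
With Lemma \ref{LemCollar}(b), this proves the first part of \eqref{eq:claim}.

Suppose $U_p(z_p)=0$. Then both signs occur in $V_0$, and the common distance $r=|z^i-z|$ is positive. By \eqref{eq:far} and \eqref{eq:v},
$$\nabla v_i=v_i\,\big((z^i-z)/r+o(1)\big)\qquad(i\in V_0).$$
By Lemma \ref{LemCollar}(a) there is $t_0$ such that $\sigma_i(Z(z)\cdot z^i-t_0)>0$ for all $i\in V_0$. Using $\sum_{V_0}\sigma_i|v_i|=o(S)$, we find
$$Z(z_p)\cdot\nabla u=\frac1r\sum_{i\in V_0}|v_i|\,\sigma_i\big(Z(z)\cdot z^i-t_0\big)+o(S)>0 .$$
This proves \eqref{eq:claim}.

Consequently $U_p$ has exactly one zero on each segment of $\cC$, and this zero is simple and interior. So $\mathcal N=\cC\cap U_p^{-1}(0)$ is a compact $\cC^2$ hypersurface on which $\nabla U_p\neq0$. It is open and closed in the nodal set. Sliding along $Z$ carries a fine smoothing of $\partial\Omega$ onto $\mathcal N$.

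We carry out this construction starting from $R_1\mathbf D^{-1}\Sigma$, with $R_1$ large. By Lemma \ref{LemPoly}(b), a translate of $\mathcal N$ is the image of $R_1\Sigma$ under an ambient isotopy that moves points by at most a constant $C_N$. Take $R_1>C_N/\eps$, put $R=\ell\varrho R_1$, and translate $u$. Finally, $J(u)=\frac1N\int|\nabla u|^2\geq p/C$, which tends to infinity with $p$. \qed

\subsection{Proof of Theorem \ref{Th2}}
Let $Q$ be the nondegenerate positive solution, centred at the origin. Put $c_0=J(Q)$ and $a_0=a(f(Q))>0$. Step 2 of the proof of Proposition \ref{PropCurve} applies to $Q$. Since $L_Q$ has no radial kernel, $\beta'(Q(0))\neq0$. So the proposition holds with $I_+$ a small interval about $Q(0)$ and $I_-=-I_+$. By \eqref{eq:close}, the equation $b_i=0$ now implies
\begin{equation}\label{eq:nd}
\|\rho_i-\sigma_if(Q)\|\leq Ce^{-\mu d}.
\end{equation}

\emph{Step 1: the action.} We show that a solution given by Proposition \ref{PropRed} satisfies
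\begin{equation}\label{eq:J}
J(u)=|V|c_0-a_0^2\sum_{i<j}\sigma_i\sigma_jK(|x_i-x_j|)\big(1+O(e^{-\mu d})\big)+O\big(|V|e^{-(1+\mu)d}\big).
\end{equation}
We have
$$J(u)=\sum_iJ(v_i)+\sum_{i<j}\int\rho_i(\cdot-x_i)v_j-\sum_{i\neq j}\int f(v_i)v_j-\int D,$$
where $D=H(u)-\sum_iH(v_i)-\sum_{i\neq j}f(v_i)v_j$. Let $r\leq r'$ be the distances to the two nearest centres, so that $r+r'\geq d$. Taylor expansion about the nearest bump gives
$$|D|\leq C(1+r')^{3N}e^{-r-(1+\gamma)r'}\leq Ce^{-(1+\nu)d}e^{-\nu r}.$$
By \eqref{eq:nd}, \eqref{eq:conv} and \eqref{eq:far}, each integral in the two middle sums equals $\sigma_i\sigma_ja_0^2K(|x_i-x_j|)(1+O(e^{-\mu d}))$.

Finally, $-\Delta v_i-g(v_i)=\cR_i$, and $v_i$ is close to $\sigma_iQ(\cdot-x_i)$ in $H^1\cap L^\infty$. By nondegeneracy, its $H^1$-distance to the translates of $\sigma_iQ$ is $O(\|\cR_i\|_{L^2})$. So $J(v_i)=c_0+O(\|\cR_i\|_{L^2}^2)$, and \eqref{eq:R} yields \eqref{eq:J}.

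\emph{Step 2: long planar frames.} Take the frame with $n=0$, without posts or chords. This is the pattern of \cite{MPW}, but we need it with exponentially many bumps relative to their distance. We claim that the construction of Proposition \ref{PropBal} gives a solution for \emph{all} integers $p\geq p_0$ and $q$ with
$$0<\vartheta=p/(s_kq)-1\leq\vartheta_0,$$
where $p_0$ is large, $\vartheta_0$ is small, and again $L=h/\vartheta$.

In Step 1 of that proof $\omega=\mathbf r$, \eqref{eq:Psi} still holds, and $x_j-x_i=\ell(y_j-y_i)+O(1)$ on each link. Only Step 2 needs a change. Let $d_{ij}$ be the graph distance. The frame lies on a dilate of a fixed plane graph, and unlinked points are at distance at least $\sqrt{3/2}$. So there is a fixed $\theta>0$ with $|y_i-y_j|\geq1+2\theta d_{ij}$ whenever $d_{ij}\geq2$. Summing along a shortest path gives
\begin{equation}\label{eq:graph}
|x_i-x_j|\geq\ell(1+\theta d_{ij})\qquad\text{if }d_{ij}\geq2 .
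\end{equation}
Define $\phi$ as the sum, over unlinked pairs $\{i,j\}$, of $F_{ij}$ times the unit flow from $i$ to $j$ spread evenly over the shortest paths. It is equivariant, and it has the required sums because $F_{ij}=-F_{ji}$. Every point has at most three links, so
$$|\phi|\leq C\sum_{l\geq2}4^le^{-\ell(1+\theta l)}\leq Ce^{-(1+2\theta)\ell}.$$
Thus \eqref{eq:Ftilde} holds uniformly in $p$, and the claim follows. The solution is not radial, since it consists of many isolated bumps.

\emph{Step 3: choice of $p$ and $q$.} For large $r$ put $r^*=\lambda(s_k\psi(r))=r+h+O(1/r)$. The function $r^*/r$ has derivative $-h/r^2+O(r^{-3})$. So the equation $r^*/r=1+\vartheta$ has a unique large solution $r_\vartheta=h/\vartheta+O(1)$.

At the fixed point, $\tilde F$ has size $T$ on the sides and $s_kT$ on the spokes, and it is parallel to the corresponding members of the frame. Define $r$ by $a_0^2\psi(r)=T$. By \eqref{eq:Ftilde} and \eqref{eq:nd}, the link vectors have these directions and the lengths $r$ and $r^*$, up to errors $O(e^{-\mu\ell})$. Since the frame closes up,
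$$pr=s_kqr^*+O(pe^{-\mu\ell}),$$
and hence $r=r_\vartheta+O(e^{-\mu\ell})$. There are $k(3p+q-1)$ bumps. By \eqref{eq:J} and \eqref{eq:graph},
\begin{equation}\label{eq:Jpq}
J(u)=k(3p+q-1)c_0+\mathcal E+O(pe^{-(1+\mu)r_\vartheta}),\qquad\mathcal E=ka_0^2\big(pK(r_\vartheta)-qK(r_\vartheta^*)\big).
\end{equation}
As $K(r^*)=s_kK(r)(1+O(r^{-2}))$, the number $\mathcal E$ is positive and comparable to $pK(r_\vartheta)/r_\vartheta$.

Given a large $E$, choose an integer $t$ such that $e:=E-k(t-1)c_0\in[1,1+kc_0)$. Put $q=t-3p$, and for the moment let $p$ be real. As $\vartheta$ runs through $(0,\vartheta_0]$, both $p$ and $q$ remain comparable to $E$, and $\mathcal E$ takes all values in $(0,E/C]$. Hence $\mathcal E=e$ for some real $p$, and then $r_\vartheta=\log E+O(\log\log E)$.

Rounding $p$ to an integer changes $\vartheta$ by $O(1/E)$. It changes $r_\vartheta$ and $r_\vartheta^*$ by $O(\log^2E/E)$, and $\mathcal E$ by $O(\log^CE/E)$. The error term in \eqref{eq:Jpq} is $O(E^{-\mu}\log^CE)$. Decreasing $\mu$, we obtain $|J(u)-E|\leq E^{-\mu}$. \qed

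\subsection{Proof of Proposition \ref{PropSharp}}
This is a sliding argument. By symmetry assume $G\leq0$ on $[0,\infty)$. Bound states are of class $\cC^2$ and tend to $0$ at infinity. Suppose $\bar u=\max u>0$. If $G(\bar u)=0$, then $g(\bar u)=0$, and the strong maximum principle makes $u$ constant. So $G(\bar u)<0$.

For small $\eps>0$, the function $G_\eps(s)=G(s)+\eps s$ attains its maximum over $[0,\bar u]$ only at interior points. Let $s_0$ be the largest of them. The solution of
$$w'=-\sqrt{2(G_\eps(s_0)-G_\eps(w))},\qquad w(0)=\bar u,$$
decreases strictly to $s_0$ on $[0,\infty)$ and satisfies $-w''=g(w)+\eps$. The function $x_1-w^{-1}(u(x))$ has a maximum $t$ on the bounded set $\{u>s_0\}$. At a maximum point, $u$ touches $w(x_1-t)$ from below. There $-g(u)=\Delta u\leq w''=-g(u)-\eps$, which is absurd.

Thus $u\leq0$. By the strong maximum principle $u<0$, and $u$ is radial by \cite{LiNi}. \qed

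\end{document}
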